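# Non-ergodicity of the Fermi–Pasta–Ulam–Tsingou chain at high energies

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Fermi–Pasta–Ulam–Tsingou $\beta$-chain with fixed ends and sufficiently many particles is shown to be non-ergodic at almost every energy above a threshold that does not depend on the number of particles. In particular, long chains are non-ergodic at almost every positive value of the energy per particle. The obstruction is a positive measure set of KAM tori around a discrete breather. No genericity or non-resonance hypothesis is imposed. The $\alpha+\beta$ chain is also shown to be non-ergodic at almost every sufficiently high energy, for all but countably many $\alpha$.

## 1 Introduction

Does the Fermi–Pasta–Ulam–Tsingou (FPUT) chain become ergodic once it is given enough energy? We show that it does not. On almost every high energy level of a long chain, a set of initial conditions of positive probability gives quasi-periodic motions. In these motions a few particles keep most of the energy forever.

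The chain was introduced in [FPU] to test the ergodic behaviour on which statistical mechanics relies, and at small energy it failed the test. Izrailev and Chirikov [IC] argued that statistical behaviour sets in above a stochasticity threshold. The picture suggested by numerical experiments is that the chain is ergodic outside a low-energy KAM regime, see e.g. [GMMP, LBGV]. As far as we know, it has remained open whether the Liouville measure is actually ergodic there.

**Low energies.** Nishida [N] applied KAM theory to the $\beta$-chain with fixed ends under a non-resonance hypothesis. Rink [R1, R2] treated periodic chains and removed that hypothesis, and Henrici and Kappeler [HK] treated the $\alpha+\beta$ chain. These results use the normal form at the ground state, so they give non-ergodicity for energies below a small $E_*(N)$. At a fixed energy per particle, the available results concern adiabatic invariants over long but finite times, see [GMMP] and the survey [BCM].

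**Discrete breathers** are localized periodic motions. In the FPUT chain they were found by Sievers and Takeno [ST] and by Page [P]. For a purely quartic potential, time and space separate [K, Fl]. Existence was proved variationally in [AKK], by a centre manifold reduction in [J], and by continuation from the quartic chain in [YD]. Linear stability of the Page mode was shown numerically in [FG], and Yoshimura [Y2] studied it analytically in finite periodic chains. We claim no novelty for the breather itself. Linear stability, however, does not imply non-ergodicity. For that one needs a non-degeneracy condition on all $N$ frequencies.

**Averaging over a fast coherent motion.** Our strategy comes from the work of Rom-Kedar and Turaev [RT] on gases of repelling particles. They rescale a high energy level so that the lower order forces become small, and put almost all the energy into one synchronous periodic motion. The slow degrees of freedom are then held at a minimum of the potential averaged over this motion, and KAM theory applies. In [RT] the required non-degeneracy is a genericity assumption on the interaction.

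The FPUT interaction is prescribed, so its non-degeneracy has to be proved. We use two observations.

- When the harmonic coefficient is continued to negative values, the averaged potential loses its minimum one direction at a time. Each slow frequency then has a branch point of its own, so it cannot enter a linear relation.
- The remaining modes decay along the chain at different rates. Exciting distant slow modes therefore shifts their frequencies independently.

Herman used analytic continuation to exclude linear relations among planetary frequencies [Fe]. The weak non-degeneracy condition is Rüssmann's [Ru], and the use of actions of very different sizes goes back to Arnold [A].

Section 2 states a general criterion (Theorem 1), the main result (Theorem 2), and its extension to the $\alpha+\beta$ chain (Theorem 3). The criterion is proved in Section 3. The breather is constructed in Section 4, and its non-degeneracy is proved in Section 5. A discussion follows, and the appendix contains the numerical bounds on the breather profile.

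## 2 Setup and main results

### 2.1 Assumptions on a family of periodic orbits

Let $H$ be a real-analytic Hamiltonian with $N$ degrees of freedom. Let $\Gamma_\mu$ be an analytic family of periodic orbits of minimal period $2\pi\mu$, where $\mu$ runs over an open interval and the energy $E(\mu)$ is not constant.

**PO1: Ellipticity assumption.** *The $2N-2$ non-trivial multipliers of $\Gamma_\mu$ are $e^{\pm2\pi i\rho_k(\mu)}$, $k=1,\dots,N-1$, with real-analytic real $\rho_k$. They are pairwise distinct for at least one $\mu$.*

Put $\rho=(1,\rho_1,\dots,\rho_{N-1})$. A vector $\gamma=(\gamma_0,\dots,\gamma_{N-1})\in\mathbb R^N$ is a *relation* if $\gamma\cdot\rho(\mu)\equiv0$. Split $\{1,\dots,N-1\}$ into a set $\mathcal C$ of *core modes* and a set $\mathcal S$ of *slow modes*.

**PO2: Slow non-resonance assumption.** *Every integer relation has $\gamma_k=0$ for all $k\in\mathcal S$.*

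Identical resonances among the core modes are allowed. Call $\mu$ *regular* if the multipliers are distinct, $E'(\mu)\ne0$, and $m\cdot\rho(\mu)\neq0$ for every $m\in\mathbb Z^N$ that is not a relation. All but countably many $\mu$ are regular.

Near a regular orbit take symplectic Floquet coordinates $(\theta_0,I_0,z)$, with $z_k=\sqrt{2|I_k|}\,e^{i\theta_k}$. The family is $\{z=0\}$, and the sign of each $I_k$ is fixed so that the frequency of $\theta_k$ is $\rho_k/\mu$.

For any $Q\ge4$, Birkhoff normalization removes the monomials $e^{im_0\theta_0}z^a\bar z^b$ of degree at most $Q$ for which $(m_0,a-b)$ is not a relation. By PO2, the remaining monomials depend on $z_{\mathcal S}$ only through $I_{\mathcal S}$. Since the multipliers are distinct, those of degree at most two in $z_{\mathcal C}$ depend only on the actions. Thus, in a neighbourhood depending on $Q$,

$$H=h(I_0,I_{\mathcal S})+\sum_{i\in\mathcal C}\Omega_i(I_0,I_{\mathcal S})I_i+O(|z_{\mathcal C}|^3)+O(|z|^{Q+1}).\tag{1}$$

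Put $\Omega_k=\partial h/\partial I_k$ for $k\in\{0\}\cup\mathcal S$, and $\Omega=(\Omega_0,\dots,\Omega_{N-1})$. On the family, $\Omega=\rho/\mu$ and $\partial\Omega_0/\partial I_0\ne0$. For $k\in\mathcal S$, the *shift vector*

$$A_k=(0,A_{1k},\dots,A_{N-1,k})$$

is the derivative of $\Omega/\Omega_0$ with respect to $I_k$ at $I_{\mathcal S}=0$, taken at constant $\Omega_0$.

**PO3: Spanning assumption.** *For all but countably many regular $\mu$, the vectors $\partial_\mu^p\rho$, $p\geq 0$, and $A_k$, $k\in\mathcal S$, span $\mathbb R^N$.*

We say that an orbit is *surrounded by KAM tori* if each of its neighbourhoods in its energy level contains a union of $N$-dimensional quasi-periodic invariant tori of positive Liouville measure. The flow on that level is then not ergodic.

**Theorem 1.** *Under PO1–PO3, the orbit $\Gamma_\mu$ is surrounded by KAM tori for almost every $\mu$.*

### 2.2 The chain at high energy

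The FPUT chain with $N$ particles and fixed ends $q_0=q_{N+1}=0$ has the Hamiltonian

$$H=\sum_{n=1}^N\frac{p_n^2}{2}+\sum_{j=0}^NV(q_{j+1}-q_j),\qquad V(r)=\frac{r^2}2+\alpha\frac{r^3}3+\beta\frac{r^4}4,\quad\beta>0.\tag{2}$$

**Theorem 2.** *There are absolute constants $N_0$ and $E_0$ with the following property. Let $\alpha=0$, $\beta>0$ and $N\ge N_0$. Then, for almost every $E>E_0/\beta$, the level $H=E$ contains an elliptic periodic orbit surrounded by KAM tori. In particular, the chain is not ergodic on this level.*

The threshold applies to the *total* energy. Taking $E=Ne$, and discarding one null set for each $N$, gives the following.

**Corollary.** *For almost every energy per particle $e>0$, the $\beta$-chain is non-ergodic for all $N>\max\{N_0,E_0/(\beta e)\}$.*

**Theorem 3.** *There is a countable set $\mathcal A\subset\mathbb R\setminus\{0\}$ such that, if $\alpha/\sqrt\beta\notin\mathcal A$ and $N\geq N_0$, the conclusion of Theorem 2 holds for almost every $E$ above a threshold $E_1(N,\alpha,\beta)$.*

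## 3 Tori near a family of elliptic orbits

This section proves Theorem 1. We take the slow actions small and the core actions much smaller. The slow actions then detune the core frequencies by far more than the size of any resonant core term.

We use a weakened form of Theorem 2.1 of [XL], in which only the polynomial dependence on the Diophantine constant is retained.

**KAM theorem with parameters.** *Given $r\ge1$ and $\tau>N-1$, there is an exponent $n_0=n_0(N,r,\tau)$ with the following property. Let $\omega(\xi)\cdot J+f(\theta,J,\xi)$ be real-analytic on a fixed complex neighbourhood of $\mathbb T^N\times\{0\}$, and $C^r$ in a parameter $\xi$ from a fixed box. Let $\omega$ lie in a fixed bounded subset of $C^r$. Suppose that $\varkappa$ is small enough, and that $f$ and its $\xi$-derivatives up to order $r$ are bounded by $\varkappa^{n_0}$.*

*Then there are a map $\omega_*$, $\varkappa$-close to $\omega$ in $C^r$, and embeddings $\Phi_\xi(\varphi)$, $\varkappa$-close to $(\varphi,0)$ in $C^1$ jointly in $(\varphi,\xi)$, such that $\Phi_\xi(\mathbb T^N)$ is an invariant torus with frequency $\omega_*(\xi)$ whenever*

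$$|m\cdot\omega_*(\xi)|\ge\varkappa|m|^{-\tau}\quad\text{for all }m\in\mathbb Z^N\setminus\{0\}.\tag{3}$$

*Proof of Theorem 1.* It suffices to work near a regular $\mu$ at which the vectors in PO3 span. Choose $r\ge1$ so that derivatives of order $p\le r$ suffice. Put $\tau=(N+1)r$, fix an integer $n>4n_0$, and take (1) with $Q=3n$.

The vectors $\partial_{I_0}^p\Omega$, $p\le r$, and $\partial_{I_k}\Omega$, $k\in\mathcal S$, span $\mathbb R^N$ at the chosen orbit. Hence there are an interval $U$ around its action and a constant $c>0$ with the following property. For every unit vector $\gamma$, one of these derivatives of $\gamma\cdot\Omega$ exceeds $c$ in absolute value for all $I_0\in U$ and all small $I_{\mathcal S}$.

For $\xi\in\mathcal P=U\times[1,2]^{N-1}$ define $I(\xi)$ by

$$I_0=\xi_0,\qquad |I_k|=\varepsilon\xi_k\quad(k\in\mathcal S),\qquad |I_i|=\varepsilon^n\xi_i\quad(i\in\mathcal C).$$

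Substitute $I=I(\xi)+\varepsilon^nJ$ in (1) and divide by $\varepsilon^n$. Up to a constant, the result is

$$\omega_\varepsilon(\xi)\cdot J+O(\varepsilon^{n/2}),\qquad \omega_\varepsilon(\xi)=\Omega(\xi_0,I_{\mathcal S}(\xi)).$$

The estimate holds, with $\xi$-derivatives, on a complex domain independent of $\varepsilon$. So the KAM theorem applies with $\varkappa=\varepsilon^2$.

For each unit $\gamma$, some derivative of $\gamma\cdot\omega_*$ of order at most $r$, in a single variable, exceeds $c\varepsilon/2$ in absolute value on all of $\mathcal P$. If $|g^{(p)}|\ge d$ on an interval and $p\ge1$, the set $\{|g|\le\eta\}$ has measure at most $C_p(\eta/d)^{1/p}$, see [Ru]. If the derivative in question has order zero, (3) holds automatically for $m/|m|=\gamma$. Thus (3) fails on a set of measure at most

$$C\sum_{m\ne0}(\varepsilon|m|^{-\tau})^{1/r}=O(\varepsilon^{1/r}).$$

Now use $(\theta,\xi')$, where $I=I(\xi')$, as coordinates in phase space. The map sending $(\varphi,\xi)$ to the coordinates of $\Phi_\xi(\varphi)$ is $C^1$-close to the identity. So the invariant tori fill $\mathbb T^N\times\mathcal P$ up to measure $o(1)$ as $\varepsilon\to0$. They lie in $\{|z|\le C\sqrt\varepsilon\}$.

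Fix $\eta>0$ and a sequence $\varepsilon\to0$. Let $\mathcal N\subset h(U,0)$ be the set of energies on whose level the constructed tori contained in $\{|z|<\eta\}$ have measure zero. By Fubini's theorem, $H^{-1}(\mathcal N)$ meets $\mathbb T^N\times\mathcal P$ in measure $o(1)$. On the other hand, $H\to h(\xi_0',0)$ in $C^1$ and $\partial_{I_0}h\neq0$, so this measure is at least $c'|\mathcal N|-o(1)$. Hence $|\mathcal N|=0$. Letting $\eta\to0$ along a sequence proves the theorem. ∎

## 4 Breathers in a long chain

We first find a synchronous motion of the purely quartic chain. We then continue it to finite energies and prove that it stays elliptic, uniformly in $N$.

### 4.1 The high energy limit

Scaling $q$ by $\sqrt\beta$ reduces (2) to $\beta=1$ and replaces $E,\alpha$ by $\beta E,\alpha/\sqrt\beta$. Write $N=M_0+M$, where $M_0$ is a constant fixed in Lemma 4.1. Renumber so that the moving particles are $-M_0<n\le M$ and the bonds are $-M_0\le j\le M$. Put

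$$u_n=(-1)^{n+1}q_n,\qquad s_j=(Du)_j=u_j+u_{j+1},\qquad L=DD^\top,$$

with $u=0$ at the walls. Then $(Ls)_j=s_{j-1}+2s_j+s_{j+1}$, except that at an end bond the missing neighbour is dropped and the diagonal entry is $1$. Note that $\|D\|\le2$.

Products of sequences are taken componentwise. We write $\langle f\rangle$ for the time average and $(f,g)=\langle\sum_jf_j\bar g_j\rangle$. The constants $c,C$ do not depend on $M$.

Replacing $u(t)$ by $\mu^{-1}u(t/\mu)$ gives

$$\ddot u+D^\top\big(s_j^3+(-1)^jb\,s_j^2+\nu s_j\big)_j=0,\qquad \nu=\mu^2,\quad b=\alpha\mu.\tag{4}$$

The original energy is $\nu^{-2}$ times the energy of (4). Until the proof of Theorem 3 we take $b=0$.

Let $x(t)$ be the even solution of $\ddot x+x^3=0$ with minimal period $2\pi$ and $x(0)>0$. It is *antiperiodic*: $x(t+\pi)=-x(t)$. If $a=La^3$, then $u=x(t)D^\top a^3$ solves (4) at $\nu=0$, with $s=ax(t)$. Put

$$W=\operatorname{diag}(a),\qquad B=3D^\top W^2D.$$

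**Lemma 4.1.** *There is $M_0$ such that, for $M_0\le M\le\infty$, the equation $a=La^3$ has a positive solution, uniformly bounded in $\ell^2$, with the following properties.*

1. *$a_0>0.6$, $0.3<a_{\pm1}<0.4$, and $a_j^3\le a_{j+1}\le2a_j^3$ for $1\le j<M$. The mirror inequalities hold for negative $j$.*
2. *The eigenvalues $\lambda_0>\lambda_1>\dots>0$ of $B$ are simple, and*
$$\lambda_0=3,\qquad 0.84<\lambda_1<0.92,\qquad 0.3<\lambda_2<0.374,\qquad \lambda_3<0.02.\tag{5}$$
3. *As $M\to\infty$, both $a$ and $B$, extended by zero, converge in norm to their values at $M=\infty$.*

*Proof.* The appendix gives a solution on all of $\mathbb Z$ for which $3WLW$ satisfies (5). The operators $3WLW$, $3LW^2$ and $B$ have the same non-zero spectrum, so $1-3LW^2$ is invertible.

As the walls recede, $L$ converges strongly. Since $W$ is compact, $LW^2$ converges in norm. The implicit function theorem gives solutions for all large $M_0,M$, converging in $\ell^2$ to the solution on $\mathbb Z$. The same argument at fixed $M_0$ gives item 3. The strict inequalities in (5) persist, and $\lambda_0=3$ because $3WLWa^2=3a^2$.

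If $\lambda e=3LW^2e$, then the components of $e$ beyond $j$ satisfy

$$(1-3\lambda^{-1}L_{>j}W^2)\,e_{>j}=3\lambda^{-1}a_j^2e_j\,\delta_{j+1}.\tag{6}$$

Here $L_{>j}$ is the corresponding block of $L$, and $\delta_{j+1}$ is a coordinate vector. Take $e=a$, $\lambda=3$ and $j\ge1$. The matrix $L_{>j}W^2$ has non-negative entries and norm less than $1/2$. Its Neumann series gives positivity and item 1. Finally, $B$ is a positive Jacobi matrix on an interval or a half-line, with non-zero off-diagonal entries, so its eigenvalues are simple. ∎

Thus $a_m$ decays faster than any exponential, uniformly in $M$, and $a_m=\min_{j\le m}a_j$ for large $m$. Each $v_n$ is an alternating sum of the $(Dv)_j$ with $j<n$. Hence, for large $m$,

$$\sum_{j\le m}a_j^2|(Dv)_j|^2\ge c\,a_m^2m^{-2}|v|^2\qquad\text{if }v_n=0\text{ for }n>m+1.\tag{7}$$

At $\nu=0$ the linearized equation splits into the scalar equations $\ddot\phi+\lambda_kx^2\phi=0$. By Yoshida's formula [Y1], half the trace of the monodromy of $\ddot\phi+\lambda x^2\phi=0$ over the time $\pi$ is

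$$\Delta(\lambda)=\sqrt2\cos\Big(\frac\pi4\sqrt{1+8\lambda}\Big).\tag{8}$$

This function decreases from $1$ to $-1$ on $[0,1]$, is less than $-1$ on $(1,3)$, and crosses $-1$ transversally at $3$. For $k\ge1$ define $\rho_k\in(0,1)$ by $\cos\pi\rho_k=\Delta(\lambda_k)$. Then

$$\rho_k+\rho_l\ne1\qquad\text{for all }k,l\ge1.\tag{9}$$

Indeed, equality would mean $\sqrt{1+8\lambda_k}+\sqrt{1+8\lambda_l}=4$. By (5), these square roots lie in $(2.77,2.9)$ for $k=1$, in $(1.8,2)$ for $k=2$, and in $(1,1.08)$ for $k\ge3$.

### 4.2 Continuation and ellipticity

Let $M$ be finite. For an antiperiodic solution of (4) put

$$P=\operatorname{diag}(3s_j^2+\nu),\qquad \mathcal L=\partial_t^2+D^\top PD.$$

Let $\mathcal M$ be the monodromy matrix of $\mathcal LY=0$ over the time $\pi$. It is symplectic, and it has the eigenvalue $-1$ because $\mathcal L\dot u=0$. Hence

$$\det(\mathcal M-\zeta)=(2\zeta)^N(w+1)\,\chi(w,\nu),\qquad w=\tfrac12(\zeta+\zeta^{-1}),$$

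where $\chi$ is a real monic polynomial of degree $N-1$ in $w$. On $\pi$-periodic functions consider

$$T(\vartheta,\nu)=-(\partial_t+i\vartheta)^2-D^\top PD.$$

If $e^{i\pi\vartheta}\ne\pm1$, the multiplicity of $\cos\pi\vartheta$ as a root of $\chi$ is at least $\dim\ker T(\vartheta,\nu)$.

We shall use *Rellich's lemma* [AKLM]: if a monic polynomial depends analytically on one real parameter and has only real roots, then its roots can be labelled analytically.

**Lemma 4.2.** *There are $\nu_0>0$ and $\vartheta_1\in(0,1)$, independent of $M$, such that the following holds.*

1. *For $|\nu|<\nu_0$, equation (4) has an even antiperiodic solution, analytic in $\nu$, with $\|u-xD^\top a^3\|_{H^2}\le C|\nu|$. The operator $\mathcal L$ is invertible on even antiperiodic functions.*
2. *For $|\nu|<\nu_0$, the second lowest eigenvalue of $T(\vartheta_1,\nu)$ is positive.*
3. *For $0\le\nu<\nu_0$, the roots of $\chi$ are $\cos\pi\rho_k(\nu)$, where the $\rho_k(\nu)\in(0,\vartheta_1)$ are analytic and continue the numbers $\rho_k$ above.*

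*Proof.* For $\lambda\in[0,0.92]\cup\{3\}$, the operator $\partial_t^2+\lambda x^2$ is uniformly invertible on even antiperiodic functions. Indeed, by (8), its only antiperiodic null vector for these $\lambda$ is the odd function $\dot x$ at $\lambda=3$. Diagonalizing $B$ orthogonally bounds $\mathcal L^{-1}$ at $\nu=0$ independently of $M$. The nonlinearity is also bounded independently of $M$, so the implicit function theorem gives item 1.

Choose $\vartheta_1$ with $-1<\cos\pi\vartheta_1<\Delta(0.92)$. The operator $-(\partial_t+i\vartheta_1)^2-\lambda x^2$ is positive at $\lambda=0$ and decreases with $\lambda$. By (8), it has a kernel for exactly one $\lambda\in[0,3]$. That value lies in $(0.92,1)$, and the kernel is one-dimensional. So the second eigenvalue of $T(\vartheta_1,0)$ is at least some $c>0$. Since $P$ changes by $O(|\nu|)$, item 2 follows.

Item 3 is an index count in the manner of Bott [B]. For $\nu\ge0$, the form $\sum_j\langle P_j\rangle|(Dv)_j|^2$ is positive definite. Thus, for small $\vartheta>0$, $T$ is negative on constants and has at least $N$ negative eigenvalues. By item 2, each of the eigenvalues numbered $2,\dots,N$ vanishes at some $\vartheta\in(0,\vartheta_1)$. This accounts for all the roots of $\chi$. They are simple at $\nu=0$, and Rellich's lemma applies for $\nu>0$. ∎

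Let $\Gamma_\mu$, $0<\mu<\sqrt{\nu_0}$, be the corresponding orbits of (2). Their minimal period is $2\pi\mu$, since the first Fourier coefficient of $u$ does not vanish for small $\nu_0$. By Lemma 4.2 and (9), this family satisfies PO1.

## 5 Non-degeneracy of the breather

We first show that slow modes enter no relation at all. We then show that the shift vectors detect every relation among the core modes.

### 5.1 The slow modes and the averaged potential

**Lemma 5.1.** *There is $K\geq M_0$ such that, for all finite $M>K+1$, every relation has $\gamma_k=0$ for $k>K+M_0$.*

*Proof.* Put $d_j=3\langle x^2\rangle a_j^2$ and $\delta=d_{K+1}$, with $K$ large. We continue the frequencies to $-2\delta\le\nu\le0$. Let

$$X=\{v:\ v_n=0\text{ for }n\le K+1\},\qquad \dim X=M-K-1.$$

For $v\in X$, the vector $e=Dv$ is supported on the bonds $j>K$.

*Step 1: reduction to the averaged potential.* Let $\Pi$ be the orthogonal projection onto constant functions with values in $X$. Let $T^\perp$ be the compression of $T$ to $\ker\Pi$. We compare $T$ with

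$$T_0=-\partial_t^2-x^2B_K,$$

where $B_K$ is obtained from $B$ by setting $a_j=0$ for $j>K$.

The operator $B_K$ vanishes on $X$. By (7), its spectrum on $X^\perp$ lies in $[ca_K^2K^{-2},3]$. For $0<\lambda\le3$, the lowest $\pi$-periodic eigenvalue of $-\partial_t^2-\lambda x^2$ is at most $-\lambda\langle x^2\rangle$. The others are at least $c$, by (8). So $T_0$ is invertible on $\ker\Pi$, with norm from $L^2$ to $H^2$ at most $\Lambda=CK^2a_K^{-2}$.

For complex $|\vartheta|^2\le10\delta$ and $|\nu|\le2\delta$, we have $\|T-T_0\|_{H^2\to L^2}\le C\sqrt\delta$. Since $\Lambda\sqrt\delta\le CK^2a_K$ is small, $\|(T^\perp)^{-1}\|\le2\Lambda$.

Write $\sigma=\vartheta^2$. By the Schur complement formula, $\ker T$ is isomorphic to $\ker(\sigma-F)$, where $F$ is the operator on $X$ with the form

$$F[v]=\sum_{j>K}\langle P_j\rangle|e_j|^2+\big((T^\perp)^{-1}f,f\big),\qquad f=(1-\Pi)D^\top Pe.$$

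The first term is the Hessian of the potential energy averaged over the breather.

Time reversal shows that $F$ is even in $\vartheta$, so it is analytic in $\sigma$. It is Hermitian for $\sigma>0$, and hence for all real $\sigma$. By Lemma 4.2,

$$\langle P_j\rangle=d_j+\nu+O\big(|\nu|(a_j+|\nu|)\big),\qquad |P_j|\le C(d_j+|\nu|).$$

The second term of $F[v]$ is therefore at most $C\Lambda\delta\sum(d_j+|\nu|)|e_j|^2$ in absolute value. For large $K$ we obtain

$$\Big|F[v]-\sum_{j>K}(d_j+\nu)|e_j|^2\Big|\le\frac1{10}\sum_{j>K}(d_j+|\nu|)|e_j|^2.\tag{10}$$

In particular, for real $\sigma$ and $-2\delta\le\nu\le0$ we have $\|F\|<10\delta$. Moreover, $F>0$ at $\nu=0$ and $F<0$ at $\nu=-2\delta$.

*Step 2: $\dim\ker F\le1$.* Let $\nu<0$. Let $m$ be the first index above $K$ with $d_m\le10|\nu|$, or $m=M$ if there is none.

Suppose $v\ne0$ is supported on the particles $K+2,\dots,m$. Then $e_m$ is an alternating sum of the preceding $e_j$. By the Cauchy–Schwarz inequality and the decay of $d_j$,

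$$|\nu||e_m|^2\le\tfrac15\sum_{j<m}d_j|e_j|^2.$$

So (10) gives $F[v]\ge(0.9-0.11-0.22)\sum_{j<m}d_j|e_j|^2>0$.

Suppose instead that $v\neq0$ is supported on $m+2,\dots,M$. Then $d_j\le|\nu|/2$ on the support of $e$, so $F[v]<0$. The dimensions of these two subspaces add up to at least $\dim X-1$, which proves the claim.

*Step 3: the roots of $\chi$ are real for $-2\delta\le\nu\le0$.* Each ordered eigenvalue of $\sigma-F(\sigma,\nu)$ changes sign on $[-10\delta,10\delta]$. This gives $M-K-1$ roots $\cos\pi\sqrt\sigma$ with $|\sigma|<10\delta$, counted with multiplicity. By Step 2, at most one of them has $\sigma=0$.

By (7), $T(\sqrt{10\delta},\nu)$ is negative on constants with values in $X^\perp$, a space of dimension $K+M_0+1$. Together with Lemma 4.2(2), this gives $K+M_0$ further roots $\cos\pi\vartheta$, with $\sqrt{10\delta}<\vartheta<\vartheta_1$.

We have found all $N-1$ roots. The two groups are disjoint, and $w=1$ is never a multiple root.

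*Step 4: branch points.* By Rellich's lemma, the roots are analytic on $(-2\delta,\nu_0)$. For $k\le K+M_0$, the function $\rho_k$ is analytic on this whole interval.

For $k>K+M_0$, the function $\sigma_k=\rho_k^2$ is analytic there. It is positive for $\nu\ge0$ and negative near $-2\delta$. Let $\nu_k$ be the largest point at which it changes sign. Then $\rho_k$ continues real-analytically to $(\nu_k,\nu_0)$, but not across $\nu_k$. The points $\nu_k$ are distinct, because $w=1$ is never a multiple root.

Suppose a relation involves some $k>K+M_0$, and take the one with the largest $\nu_k$. The relation expresses $\rho_k$ through functions that are real-analytic across $\nu_k$. This is a contradiction. ∎

Fix this $K$, and put

$$\mathcal C=\{1,\dots,K+M_0\},\qquad \mathcal S=\{K+M_0+1,\dots,N-1\}.$$

Lemma 5.1 implies PO2. Note that $\mathcal C$ does not depend on $N$.

### 5.2 The shifts of the core frequencies

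Let $Y_k\neq0$ solve $\mathcal LY_k=0$ and $Y_k(t+\pi)=e^{i\pi\rho_k}Y_k(t)$, and put $y_k=DY_k$. When the multiplier is simple, $\overline{Y_k(-t)}$ is a multiple of $Y_k(t)$. So the sequence $|y_k|^2$ is even and $\pi$-periodic in $t$.

For $i\in\mathcal C$ and $k\in\mathcal S$ put $g_+=sy_iy_k$, $g_-=sy_i\bar y_k$ and $\mathcal G=-6D\mathcal L^{-1}D^\top$. Define

$$R_{ik}=\big(|y_i|^2+s\,\mathcal G(s|y_i|^2),\,|y_k|^2\big)+(\mathcal Gg_+,g_+)+(\mathcal Gg_-,g_-).\tag{11}$$

In the first term, $\mathcal L$ is inverted on even antiperiodic functions. In the other two, it is inverted on functions with the same multiplier over the time $\pi$ as $g_\pm$.

**Lemma 5.2.** *For regular $\mu$, the matrices $(A_{ik})$ and $(R_{ik})$, $i\in\mathcal C$, $k\in\mathcal S$, differ by non-zero factors in their rows and columns.*

*Proof.* Take the solution of the truncated normal form (1) with amplitudes $\epsilon_i,\epsilon_k$ in the modes $i,k$ and with $\Omega_0$ unchanged. It gives an expansion

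$$u+(\epsilon_iY_i+\epsilon_kY_k+\text{c.c.})+\dots,$$

with corrected frequencies, which solves (4) up to $O(|\epsilon_i|^2+|\epsilon|^4)$. The frequency of $Y_i$ is shifted by $A|\epsilon_k|^2$, where $A$ is $A_{ik}$ times a non-zero factor depending on $k$.

At second order, the coefficients of $|\epsilon_k|^2$, $\epsilon_i\epsilon_k$ and $\epsilon_i\bar\epsilon_k$ in the bond variables are $\mathcal G(s|y_k|^2)$, $\mathcal Gg_+$ and $\mathcal Gg_-$. The last two are unique by regularity and PO2. The first is unique up to a multiple of $\dot s$, which a time shift removes.

The coefficient $Z$ of $\epsilon_i|\epsilon_k|^2$ satisfies

$$\mathcal LZ+2\sqrt{-1}\,A\dot Y_i+6D^\top\big(y_i|y_k|^2+sy_i\,\mathcal G(s|y_k|^2)+s\bar y_k\,\mathcal Gg_++sy_k\,\mathcal Gg_-\big)=0.$$

Pairing with $Y_i$ and using the symmetry of $\mathcal G$ gives $A\operatorname{Im}(\dot Y_i,Y_i)=3R_{ik}$. The symplectic product $\operatorname{Im}(\dot Y_i,Y_i)$ is non-zero because the multiplier is simple. ∎

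**Lemma 5.3.** *For all large $M$, the matrix $(R_{ik})$ has rank $|\mathcal C|$ for all but countably many $\nu\in(0,\nu_0)$.*

*Proof.* We first take $M=\infty$ and $\nu=0$. Then $s=ax$ and $y_k=e^k\phi_k(t)$. Here $e^k=Dv^k$, where $v^k$ is a unit eigenvector of $B$, and $\phi_k$ is a scalar Floquet solution with $\langle|\phi_k|^2\rangle=1$. The function $\phi_k$ has no zeros, since its Wronskian with $\bar\phi_k$ is non-zero.

Fix $i\in\mathcal C$ and put $\kappa=\kappa_i=(3/\lambda_i)^2>9$. We write $\asymp$ for two-sided bounds with positive constants.

*Step 1: decay of the core mode.* For large $j$ we have $e^i_j\neq0$. Otherwise (6) and the three-term recurrence would give $e^i=0$. Applying (6) to $e^i$ and to $a$ yields

$$\frac{e^i_{j+1}}{a_{j+1}}=\frac3{\lambda_i}\,\frac{e^i_j}{a_j}\,\big(1+O(a_{j+1}^2)\big).$$

Hence $(e^i_j)^2\asymp\kappa^ja_j^2$ for large $j$.

*Step 2: deformation of the breather.* Let $\psi=\mathcal G(s|y_i|^2)$. Let $G=(-\partial_t^2)^{-1}$ on even antiperiodic functions. This is the Neumann–Dirichlet Green operator on $[0,\pi/2]$. On that interval it preserves positivity and satisfies $Gx^3=x$ and $|Gf|\le Cx\sup|f|$. We have

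$$\psi=GL\big(3a^2x^2\psi+6a(e^i)^2x|\phi_i|^2\big).$$

Restrict this equation to $j>J$, with $J$ large. It becomes $\psi=\mathcal K\psi+f+f'$, where:

- $\mathcal K=3Gx^2L_{>J}W^2$ preserves positivity and has small norm;
- the source satisfies $0\le f_j\le C\kappa^ja_jx$, by Step 1 and Lemma 4.1;
- the boundary term $f'$ is supported at $j=J+1$, and $|f'|\le Cx$.

For $\eta\in\{4,\kappa\}$, Lemma 4.1 gives

$$\big(\mathcal K(\eta^ja_jx)\big)_j\le(3/\eta+o(1))\,\eta^ja_jx\le0.9\,\eta^ja_jx.$$

Summing the Neumann series, we get $-C4^ja_jx\le\psi_j\le C\kappa^ja_jx$ on $[0,\pi/2]$.

The function $\Psi_j=(e^i_j)^2|\phi_i|^2+a_jx\psi_j$ is even and $\pi$-periodic. Since $\kappa>4$, we conclude that, uniformly in $t$,

$$|\Psi_j|\le C\kappa^ja_j^2\ \text{ for all }j,\qquad \Psi_j\ge c\,\kappa^ja_j^2\ \text{ for large }j.\tag{12}$$

*Step 3: a distant slow mode.* Let $k=m+M_0$, with $m$ large. Apply the min–max principle, using (7) for the lower bound and the subspace $\{v_n=0,\ n\le m\}$ for the upper bound. This gives

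$$c\,a_m^2m^{-2}\le\lambda_k\le12a_m^2.$$

The eigenvalue equation reads $3a_{n-1}^2e^k_{n-1}+3a_n^2e^k_n=\lambda_kv^k_n$, and $|e^k|\le2$. Summing it downwards from $n=m$, with alternating signs, gives

$$|e^k_j|\le Cm\,a_m^2/a_j^2\qquad(j<m).\tag{13}$$

Consequently

$$\lambda_k=3\sum_ja_j^2(e^k_j)^2=3a_m^2(e^k_m)^2+O(m^3a_m^4/a_{m-1}^2).$$

Since $a_m/a_{m-1}$ decays faster than any power of $m$, it follows that $(e^k_m)^2\ge cm^{-2}$.

*Step 4: the size of $R_{ik}$.* The first term of (11) equals $\sum_j(e^k_j)^2\langle\Psi_j|\phi_k|^2\rangle$. By (12), the summand $j=m$ is $\asymp\kappa^ma_m^2(e^k_m)^2$. By (12) and (13), the other summands total $O(m^3\kappa^ma_m^4/a_{m-1}^2)$, which is negligible in comparison.

Step 1 and (13) also give $(g_\pm,g_\pm)\le Cm^2\kappa^ma_m^4$. The multiplier of $g_\pm$ has real part $-\cos\pi(\rho_i\pm\rho_k)$, which tends to $\cos\pi(1-\rho_i)$ as $m\to\infty$. By (9), this limit lies outside the compact set $\Delta(\operatorname{spec}B)$. So $\mathcal G$ is uniformly bounded in the last two terms of (11), and they are negligible too. Therefore

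$$R_{ik}\asymp\kappa_i^m\,a_m^2(e^k_m)^2\qquad(k=m+M_0,\ m\to\infty).\tag{14}$$

*Step 5: the rank.* The numbers $\kappa_i$ are distinct, and the other factors in (14) do not depend on $i$. In a non-trivial combination $\sum_{i\in\mathcal C}\gamma_iR_{ik}$, the term with the largest $\kappa_i$ dominates as $k\to\infty$. So some $|\mathcal C|\times|\mathcal C|$ minor, formed from columns with large $k$, is non-zero.

By Lemma 4.1(3), the finitely many eigenvectors and inverse operators in this minor are limits of their counterparts for finite $M$. Hence the minor is non-zero at $\nu=0$ for all large $M$.

For such $M$, choose the $Y_k$ analytically on $[0,\nu_0)$, taking as initial data a column of the adjugate of $\mathcal M-e^{i\pi\rho_k}$ that is non-zero at $\nu=0$. The minor is then meromorphic in $\nu$ and not identically zero. Its zeros and poles are isolated. ∎

### 5.3 Proofs of Theorems 2 and 3

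*Proof of Theorem 2.* Choose $N_0$ so that Lemmas 5.1 and 5.3 apply for $N\geq N_0$. We have already verified PO1 and PO2.

Take a regular $\mu$ at which the rank in Lemma 5.3 is full. Suppose $\gamma$ is orthogonal to all the vectors in PO3. By analyticity, $\gamma$ is a relation, so $\gamma_{\mathcal S}=0$ by Lemma 5.1. Then $\sum_{i\in\mathcal C}\gamma_iA_{ik}=0$ for all $k\in\mathcal S$, so $\gamma_{\mathcal C}=0$ by Lemmas 5.2 and 5.3. Finally, $\gamma\cdot\rho=0$ gives $\gamma_0=0$. This proves PO3, and Theorem 1 applies.

By Lemma 4.2, $c\mu^{-4}\le E(\mu)\le C\mu^{-4}$ with absolute constants. So $E(\mu)$ takes every value above $E_0=C\nu_0^{-2}$. Being analytic, it maps null sets to null sets. ∎

*Proof of Theorem 3.* Fix $N\ge N_0$ and $\beta=1$. At $b=\nu=0$, formulas (5) and (8) show that $\mathcal L$ is invertible on all even $2\pi$-periodic functions. So the breather continues analytically to a solution of (4) for $|b|,|\nu|<\epsilon(N)$.

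By (9), its non-trivial multipliers are simple. They therefore stay on the unit circle and depend analytically on $(b,\nu)$. Thus PO1 holds for each $\alpha$, and $\rho$ is analytic on the connected region

$$\mathcal D=\{(\alpha,\mu):\ \mu>0,\ |\alpha\mu|<\epsilon,\ \mu^2<\epsilon\}.$$

For small $\epsilon$ we also have $\partial_\mu E\ne0$ on $\mathcal D$, and $E\to\infty$ as $\mu\to0$.

A non-zero analytic function on $\mathcal D$ vanishes identically in $\mu$ for at most countably many $\alpha$. By Lemma 5.1, this applies to $\gamma\cdot\rho$ for each integer $\gamma$ with $\gamma_{\mathcal S}\neq0$. So PO2 holds outside a countable set of non-zero $\alpha$.

The vector $A_k$ is determined by the normal form up to degree four. The only divisors that enter it come from cubic monomials containing $z_k$ or $\bar z_k$. By PO1 and Lemma 5.1, none of them vanishes identically at $\alpha=0$. Hence $A_k$ is meromorphic on $\mathcal D$.

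By the proof of Theorem 2, some determinant formed from the vectors in PO3 is finite and non-zero at a point $(0,\mu)\in\mathcal D$. So PO3 also holds outside a countable set of non-zero $\alpha$. Let $\mathcal A$ be the union of these exceptional sets over $N$, and apply Theorem 1. ∎

## 6 Discussion

There is no energy above which a long $\beta$-chain with fixed ends is ergodic. The following questions are not answered here.

**Size of the stable set.** The tori lie very close to a breather, and their measure is presumably extremely small for large $N$. The results are therefore consistent with the thermalization seen in simulations. They do not decide whether one ergodic component carries nearly all of the measure.

**Exceptional energies and short chains.** Theorem 1 uses the variation of the frequencies with the energy, which is why it gives almost every energy rather than every energy. Our value of $N_0$ is not explicit. Total energies between the low-energy KAM range and $E_0/\beta$ are not covered.

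**Other chains.** For $\alpha\ne0$ we have not proved that the threshold is independent of $N$. With periodic boundary conditions the breather has two long tails. Two branch points in Lemma 5.1 could then coincide, and a further argument would be needed.

## Appendix: the profile on the whole line

We construct an even positive solution of

$$a_j=a_{j-1}^3+2a_j^3+a_{j+1}^3,\qquad j\in\mathbb Z,\tag{15}$$

and verify (5) for $3WLW$.

Let $a_1=t\in[0.376,0.3766]$. The right-hand sides of (15) for $j\ge2$ define a contraction, in the supremum norm, of the set

$$0\le a_2\le0.054,\qquad 0\le a_j\le10^{-j}\quad(j\ge3).$$

Its fixed point is positive and continuous in $t$. Since $a_2\ge t^3$, we have $0.000150<a_2^3<0.000158$.

Put $a_0=2(t-t^3-a_2^3)$ and $a_{-j}=a_j$. The equations for $j=0,\pm1$ then all reduce to

$$\Theta(t):=2a_0^3-a_0+2t^3=0.$$

At $t=0.376$ we have $a_0<0.6454$, so $\Theta<-0.001$. At $t=0.3766$ we have $a_0>0.64605$, so $\Theta>0.00007$. Hence a solution exists, with

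$$0.645<a_0<0.6461,\qquad 0.376<a_1<0.3766,\qquad a_2\le0.054.$$

The compact non-negative operator $3WLW$ has diagonal entries $6a_j^2$ and off-diagonal entries $3a_ja_{j+1}$. It preserves parity.

On even sequences it has the eigenvalue $3$, with eigenvector $a^2$, and its trace is $6\sum_{j\ge0}a_j^2<3.374$. The sum of its two largest eigenvalues is at least $6(a_0^2+a_1^2)>3.3$. So the second even eigenvalue lies in $(0.3,0.374)$.

On odd sequences the largest eigenvalue is at least $6a_1^2>0.84$. It is at most the largest row sum, which is $6a_1^2+3a_1a_2<0.92$.

Finally, the compression to $|j|\ge2$ has codimension three and row sums below $0.018$. By the min–max principle, the fourth eigenvalue is below $0.02$. This proves (5).
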